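# Regularity of the irreducible convex paving and the Ghoussoub–Kim–Lim conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Martingale transports in $\mathbb R^d$ decompose along the irreducible convex paving of De March and Touzi. We prove that, in every dimension and for all marginals, Lebesgue measure disintegrates along this paving into absolutely continuous measures. On almost every $k$-dimensional component the density is a polynomial of degree at most $d-k$. We deduce a first-order structure theorem for optimal martingale transports with absolutely continuous first marginal, and we prove the extremality conjecture of Ghoussoub, Kim and Lim in all dimensions. We disprove their uniqueness conjecture for $d\ge5$. Finally, we show that the components decouple completely whenever the second marginal is absolutely continuous.

## 1. Introduction

Let $\mu,\nu$ be probability measures on $\mathbb R^d$ with finite first moments, in convex order. Let $\mathcal M(\mu,\nu)$ be the set of couplings $\pi=\mu(dx)\pi_x(dy)$ such that $\pi_x$ has barycentre $x$. Write $(X,Y)$ for the coordinates. A set is *polar* if it is null for every such $\pi$, and *quasi-surely* (q.s.) means outside a polar set. Lebesgue measure, in any dimension, is denoted by $\operatorname{vol}$.

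De March and Touzi [DT, Theorem 2.1] proved that there is $\hat\pi\in\mathcal M(\mu,\nu)$ such that, for every $\pi\in\mathcal M(\mu,\nu)$,
$$\operatorname{supp}\pi_x\subset C(x):=\overline{\operatorname{conv}}\operatorname{supp}\hat\pi_x\qquad\mu\text{-a.e.}$$
The sets $I(x)=\operatorname{ri}C(x)\ni x$ form a partition into *irreducible components*; see also [OS]. The map $C$ takes values in the Polish space $\mathcal K$ of nonempty closed convex sets. After setting $C(x)=\{x\}$ on a $\mu$-null set, we may take it to be Borel. Let $\eta=C_\#\mu$, and let $\mu=\int\mu_K\,\eta(dK)$ be the corresponding disintegration.

### What was known

On the line, the decomposition leads to the structure of optimal plans [BJ] and to a complete duality theory [BNT]. In higher dimensions there can be uncountably many lower-dimensional components, and two obstructions appear.

**Singular conditional measures.** Dual optimizers exist only component by component. To differentiate them one needs $\mu_K$ to be absolutely continuous on $K$. For general convex partitions this fails even when $\mu$ has a density, as the Nikodym set of Ambrosio, Kirchheim and Pratelli in $\mathbb R^3$ shows [AKP]. It also fails for the plan-dependent paving of Ghoussoub, Kim and Lim [GKL, Section 9].

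This is the obstacle to Conjecture 1 of [GKL]:

> If $\mu\ll\operatorname{vol}$ and $\pi$ maximizes $\mathbb E|X-Y|$, or minimizes it and $\mu\wedge\nu=0$, then for $\mu$-a.e. $x$ the set $\operatorname{supp}\pi_x$ is the set of extreme points of its convex hull.

It is proved in [GKL] for $d=2$ with $\nu$ compactly supported, and for $d\ge3$ under extra hypotheses such as dual attainment or a subharmonic ordering. De March's structure theorem [D2] assumes that the $\mu_K$ are absolutely continuous. This was known when $\mu\ll\operatorname{vol}$ and the components have dimension $0$, $d-1$ or $d$. Caravenna and Daneri [CD] proved absolute continuity on the faces of a convex function, but irreducible components need not be the faces of a single convex function.

**Mass on the boundaries.** Components can exchange mass through their relative boundaries. It is not evident that $\nu\ll\operatorname{vol}$ prevents this, because the endpoints of disjoint segments in $\mathbb R^3$ can have positive volume [L]. De March's quasi-sure duality [D1] requires an assumption that he verifies for $d\le2$, for $d=3$ with $\nu\ll\operatorname{vol}$, and in general under the continuum hypothesis. Negligibility of the boundaries is also assumed in Wang's recent characterization of extreme mean-preserving contractions [W].

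### Results

Neither obstruction occurs.

**Theorem A (regularity of the paving).** *Let $\mu,\nu$ be arbitrary. There is a Borel set $\mathcal L\subset\mathcal K$ with $\eta(\mathcal L)=1$, whose members have disjoint relative interiors, such that $U=\bigcup_{K\in\mathcal L}\operatorname{ri}K$ is Borel and the following hold.*

*(i) There are a $\sigma$-finite measure $\sigma$ on $\mathcal L$ and a Borel function $(K,y)\mapsto\rho_K(y)$ such that, for all Borel $B$,*
$$\operatorname{vol}(B\cap U)=\int_{\mathcal L}\int_{B\cap\operatorname{ri}K}\rho_K\,d\mathcal H^{\dim K}\,\sigma(dK).$$
*For $\sigma$-a.e. $K$, with $k=\dim K$, the function $\rho_K$ is a polynomial of degree at most $d-k$ on $\operatorname{aff}K$ and is positive on $\operatorname{ri}K$. If $k<d$, then $\rho_K^{1/(d-k)}$ is concave on $K$.*

*(ii) There is a Lebesgue-null set $Z$ such that $Y\in I(X)\cup Z$ q.s.*

Thus, if $\mu$ has density $p$, then $\mu_K$ is proportional to $p\rho_K\mathcal H^{\dim K}|_K$. In particular $\mu_K\ll\mathcal H^{\dim K}$, and $\mu_K$ is log-concave if $p$ is. The degree bound is attained by radial segments, where $\rho_K(y)=|y|^{d-1}$.

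Let $P_x$ be the orthogonal projection onto the linear space $\operatorname{aff}I(x)-x$.

**Theorem B (structure of optimal plans).** *Let $\mu\ll\operatorname{vol}$. Let $c$ be continuous, with $|c(x,y)|\le c_1(x)+c_2(y)$ for continuous $c_1\in L^1(\mu)$ and $c_2\in L^1(\nu)$. Suppose that $\nabla_xc$ exists and is continuous on $O$, where $O$ is $\mathbb R^d\times\mathbb R^d$ or $\{x\ne y\}$. If $\pi$ minimizes $\pi(c)$ over $\mathcal M(\mu,\nu)$, then for $\mu$-a.e. $x$ there is an affine map $A_x$ with*
$$P_x\nabla_xc(x,y)=A_x(y)\qquad\text{for all }y\in\operatorname{supp}\pi_x\text{ with }(x,y)\in O.$$

**Theorem C.** *Conjecture 1 of [GKL] holds in every dimension. Moreover, under its hypotheses, for $\mu$-a.e. $x$ the function $|y-x|$ takes at most $2d$ values on $\operatorname{supp}\pi_x$. For minimizers with $\mu\wedge\nu\ne0$, both conclusions hold for the restriction of $\pi_x$ to $\mathbb R^d\setminus\{x\}$.*

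Conjecture 2 of [GKL] asserts that, under the same hypotheses, a minimizer has conditional laws supported on the vertices of simplices and is unique. De March [D2] disproved the first assertion, by a construction whose optimizers are unique. The second assertion also fails.

**Theorem D.** *For $d\ge5$ there are $\mu\ll\operatorname{vol}$ and $\nu$, with disjoint compact supports, for which $\mathbb E|X-Y|$ has infinitely many minimizers in $\mathcal M(\mu,\nu)$.*

**Theorem E (decoupling).** *Let $\nu\ll\operatorname{vol}$, with $\mu$ and $d$ arbitrary.*

*(i) $Y\in I(X)$ q.s. Let $\nu=\int\nu_K\,\eta(dK)$ be the disintegration of $\nu$ along the components. Then $\mathcal M(\mu,\nu)$ consists exactly of the mixtures $\int\pi_K\,\eta(dK)$ with $\pi_K\in\mathcal M(\mu_K,\nu_K)$. Almost every pair $(\mu_K,\nu_K)$ has the single component $\operatorname{ri}K$.*

*(ii) A Borel set is polar if and only if it is contained in $\{X\in N_\mu\}\cup\{Y\in N_\nu\}\cup\{Y\notin I(X)\}$ with $\mu(N_\mu)=\nu(N_\nu)=0$.*

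*(iii) Let $c\ge0$ be Borel with $\sup_\pi\pi(c)<\infty$. There are Borel functions $\varphi\in L^1_+(\mu)$, $\psi\in L^1_+(\nu)$, $h$ and $f$, with $f$ finite and convex on each component, such that*
$$c(x,y)\le(\varphi-f)(x)+(\psi+f)(y)+h(x)\cdot(y-x)\quad\text{q.s.},$$
$$\sup_\pi\pi(c)=\mu(\varphi)+\nu(\psi)+\sup_\pi\int\big(\pi_x(f)-f(x)\big)\,\mu(dx).$$

The last term is a relaxed form of $(\nu-\mu)(f)$. For non-integrable $f$, the integral can in general depend on $\pi$ [BHP].

We do not settle uniqueness of minimizers for $d=2,3,4$.

### Method

One sequence of convex functions becomes affine on every component and grows steeply away from it. Convex sequences also describe the paving in [DT, OS, ST]. We compare the volumes of parallel cross-sections of a family of components, as in [CD]. The new point is that approximate supporting functions suffice for exact volume relations, with no bound on their slopes. Lemmas 3 and 4 establish these relations. They draw on the use of gradient maps for mixed volumes in [ADM] and on McCann's displacement convexity [M].

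We freely use standard facts on Borel and analytic sets and measurable selection [K], as well as the Borel measurability of $\dim K$, $\operatorname{aff}K$ and $\{(K,y):y\in\operatorname{ri}K\}$.

## 2. Exposing the components

We need a version of the duality of [BHLP].

**Lemma 1.** *Let $c$ be Borel in $x$, continuous in $y$, and bounded as in Theorem B. For every $\varepsilon>0$ there are real-valued Borel functions $\varphi\in L^1(\mu)$, $\psi\in L^1(\nu)$ and a bounded Borel map $h$ with*
$$\varphi(x)+\psi(y)+h(x)\cdot(y-x)\le c(x,y)\ \text{ everywhere},\qquad\mu(\varphi)+\nu(\psi)\ge\inf_{\mathcal M(\mu,\nu)}\pi(c)-\varepsilon.$$

*Proof.* The map $x\mapsto c(x,\cdot)$ is Borel into the Polish space of continuous functions with locally uniform convergence. Refine the topology of the first factor to a Polish topology, with the same Borel sets, that makes this map continuous [K, 13.11]. Then $c$ is jointly continuous.

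The set $\Pi$ of all couplings is convex and compact. For bounded continuous $h$, the map $\pi\mapsto\pi(c-h(X)\cdot(Y-X))$ is continuous on $\Pi$ by uniform integrability. The minimax theorem gives
$$\inf_{\mathcal M(\mu,\nu)}\pi(c)=\sup_h\inf_{\pi\in\Pi}\pi\big(c-h(X)\cdot(Y-X)\big).$$
Choose a nearly optimal $h$ and apply Kantorovich duality. It applies because the cost becomes nonnegative after adding continuous integrable functions of $x$ and of $y$. ∎

**Proposition 2.** *There are a Borel set $\mathcal L\subset\mathcal K$ with $\eta(\mathcal L)=1$, finite convex functions $f_n$, and affine functions $a_{n,K}$, Borel in $K\in\mathcal L$, with the following properties. Put $g_{n,K}=f_n-a_{n,K}$ and $J(K)=\{y:g_{n,K}(y)\to0\}$. Then*
$$g_{n,K}\ge n\operatorname{dist}(\cdot,K),\qquad\operatorname{ri}K\subset J(K)\subset K,\qquad Y\in J(C(X))\ \text{q.s.}\tag{1}$$
*The sets $\operatorname{ri}K$, $K\in\mathcal L$, are disjoint.*

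*Proof.* The cost $-n\operatorname{dist}(y,C(x))$ vanishes q.s., and its absolute value is at most $n|x|+n|y|$. Apply Lemma 1 to it with $\varepsilon=2^{-n}$, and put
$$a_{n,x}(y)=\varphi_n(x)+h_n(x)\cdot(y-x),\qquad f_n=\sup_x\big[a_{n,x}+n\operatorname{dist}(\cdot,C(x))\big]\le-\psi_n.$$
Then $f_n$ is finite and convex, and $g_{n,x}:=f_n-a_{n,x}\ge n\operatorname{dist}(\cdot,C(x))$. For every $\pi\in\mathcal M(\mu,\nu)$,
$$\int g_{n,x}(y)\,d\pi\le-\nu(\psi_n)-\mu(\varphi_n)\le2^{-n}.$$
Hence $Y\in J_X$ q.s., where $J_x=\{g_{n,x}\to0\}$ is a convex subset of $C(x)$. For $x$ in a Borel set $E_0$ of full measure, $J_x$ carries $\hat\pi_x$ and so has closure $C(x)$. It therefore contains $I(x)$.

Suppose $x,x'\in E_0$ and $z\in I(x)\cap I(x')$. The affine functions $d_n=g_{n,x}-g_{n,x'}$ satisfy $\limsup d_n\le0$ on $I(x)$, and $d_n(z)\to0$. As $z$ is a relative interior point, $d_n\to0$ on $I(x)$, hence on its affine hull. So $J_x\subset J_{x'}$. By symmetry $J_x=J_{x'}$, and thus $C(x)=C(x')$.

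Finally, on a Borel set $\mathcal L$ of full $\eta$-measure, choose a Borel map $K\mapsto x_K\in E_0$ with $C(x_K)=K$. Put $a_{n,K}=a_{n,x_K}$. ∎

The set $U=\bigcup_{\mathcal L}\operatorname{ri}K$ is Borel, being an injective image of a Borel set. The map sending $y\in U$ to its component is Borel as well.

## 3. Two volume lemmas

Let $\Lambda$ be a nonempty compact metric space, and let $z_0,\dots,z_r:\Lambda\to\mathbb R^m$ be continuous. Call these maps **coherent** if, for every $\varepsilon>0$, there are continuous $q:\Lambda\to\mathbb R^m$ and $b_j:\Lambda\to\mathbb R$ such that the affine functions $A_{j,\lambda}(w)=q(\lambda)\cdot w+b_j(\lambda)$ satisfy
$$A_{j,\lambda'}(z_j(\lambda))+\tfrac12|z_j(\lambda)-z_j(\lambda')|^2\le A_{j,\lambda}(z_j(\lambda))+\varepsilon\tag{2}$$
for all $j,\lambda,\lambda'$. The essential point is that the slope $q$ does not depend on $j$.

Given these data, put
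$$F_j(w)=\max_\lambda\big[A_{j,\lambda}(w)+\tfrac12|w-z_j(\lambda)|^2\big].$$
Then $F_j$ is finite, $F_j-\frac12|\cdot|^2$ is convex, and
$$(F_j-A_{j,\lambda})(w)\ge\tfrac12|w-z_j(\lambda)|^2,\qquad(F_j-A_{j,\lambda})(z_j(\lambda))\le\varepsilon.\tag{3}$$

**Lemma 3.** *If $z_0,\dots,z_r$ are coherent, then $\operatorname{vol}\big((\sum_js_jz_j)(\Lambda)\big)$ is a polynomial of degree at most $m$ in $s$ on the open simplex $\{s_j>0,\ \sum s_j=1\}$.*

*Proof.* Fix $\varepsilon$. The Legendre transform $u_j=F_j^*$ is finite and superlinear, with a $1$-Lipschitz gradient. By strong convexity,
$$\Delta_j(w,p):=F_j(w)+u_j(p)-p\cdot w\ge\tfrac12|w-\nabla u_j(p)|^2.$$
By (3), $u_j(q(\lambda))\le-b_j(\lambda)$, and so $\Delta_j(z_j(\lambda),q(\lambda))\le\varepsilon$. Consider the compact set
$$Q=\{p:\text{for some }\lambda,\ \Delta_j(z_j(\lambda),p)\le\sqrt\varepsilon\text{ for all }j\},$$
which does not depend on $s$.

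Put $Z_s=(\sum s_jz_j)(\Lambda)$ and $T_s=\sum s_j\nabla u_j$. The set $T_s(Q)$ lies within distance $(2\sqrt\varepsilon)^{1/2}$ of $Z_s$.

Conversely, suppose $\min s_j\ge\sqrt\varepsilon$ and fix $\lambda$. The coercive function $p\mapsto\sum s_j\Delta_j(z_j(\lambda),p)$ has a minimizer $p$, and at that point $T_s(p)=\sum s_jz_j(\lambda)$. Comparison with $q(\lambda)$ shows that the minimum is at most $\varepsilon$. Each $\Delta_j$ is nonnegative, so $p\in Q$. Hence $Z_s\subset T_s(Q)$. Since $Z_s$ is compact, $\operatorname{vol}T_s(Q)\to\operatorname{vol}Z_s$ as $\varepsilon\to0$.

Now $T_s$ is the gradient of the convex function $u=\sum s_ju_j$. Its fibres $\partial u^*(w)$ are singletons for a.e. $w$. The area formula gives
$$\operatorname{vol}T_s(Q)=\int_Q\det\Big(\sum_js_jD^2u_j(p)\Big)\,dp.$$
This is a polynomial of degree at most $m$ in $s$. Such polynomials form a finite-dimensional space, which is closed under pointwise limits. ∎

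**Lemma 4.** *Let $z_0,z_1$ be coherent and let $\mathsf P$ be a probability measure on $\Lambda$. Suppose $\alpha_0,\alpha_1\ge0$ and $\alpha_j^m\,(z_j)_\#\mathsf P\le\operatorname{vol}$ for $j=0,1$. Then, for $0<s<1$,*
$$\operatorname{vol}\big(((1-s)z_0+sz_1)(\Lambda)\big)\ge\big((1-s)\alpha_0+s\alpha_1\big)^m.$$

*Proof.* Fix $\varepsilon$. By (3) and uniform continuity, we can partition $\Lambda$ into finitely many Borel sets $\Lambda_i\ni\lambda_i$ such that $(F_j-A_{j,\lambda_i})(z_j(\lambda))\le2\varepsilon$ for $\lambda\in\Lambda_i$. Choose pairwise distinct $q_i$, so close to $q(\lambda_i)$ that
$$e_j(w,i):=F_j(w)-q_i\cdot w-b_j(\lambda_i)$$
differs from $(F_j-A_{j,\lambda_i})(w)$ by at most $\varepsilon$ on $z_j(\Lambda)$.

Let $\gamma_j$ be an optimal coupling of $(z_j)_\#\mathsf P$ and $\sum_i\mathsf P(\Lambda_i)\delta_i$ for the cost $e_j$. The partition provides a competitor of cost at most $3\varepsilon$. So (3) gives
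$$\int|w-z_j(\lambda_i)|^2\,d\gamma_j(w,i)\le8\varepsilon.\tag{4}$$
The support of $\gamma_j$ is cyclically monotone, so
$$(q_i-q_{i'})\cdot(w-w')\ge0\qquad\text{for }(w,i),(w',i')\in\operatorname{supp}\gamma_j.\tag{5}$$

Define compact sets and weights by
$$B_{j,i}=\{w:(w,i)\in\operatorname{supp}\gamma_j,\ |w-z_j(\lambda_i)|\le\varepsilon^{1/4}\},\qquad p_i=\min_{j=0,1}\gamma_j(B_{j,i}\times\{i\}).$$
The two couplings have the same second marginal, so (4) and Chebyshev's inequality give $\sum p_i\ge1-16\sqrt\varepsilon$. Also $\operatorname{vol}B_{j,i}\ge\alpha_j^mp_i$. For $p_i>0$, put $M_i=(1-s)B_{0,i}+sB_{1,i}$. The Brunn–Minkowski inequality gives
$$\operatorname{vol}M_i\ge\big((1-s)\alpha_0+s\alpha_1\big)^mp_i.$$

By (5), for $i\ne i'$ the sets $M_i$ and $M_{i'}$ lie in opposite closed half-spaces with normal $q_i-q_{i'}$. Their intersection is therefore null. Every $M_i$ lies within distance $\varepsilon^{1/4}$ of the compact set $((1-s)z_0+sz_1)(\Lambda)$. Sum over $i$ and let $\varepsilon\to0$. ∎

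## 4. Proof of Theorem A

Take $\mathcal L$ from Proposition 2, and let $Z=\bigcup_{K\in\mathcal L}(J(K)\setminus\operatorname{ri}K)$. This is an analytic set. By (1), part (ii) follows once we show that $Z$ is null.

We may split $\mathcal L$ into countably many Borel pieces and treat each separately. For $k=0$ there is nothing to prove. For $k=d$ there are countably many components, each with null boundary. So fix $0<k<d$ and put $m=d-k$.

After a further splitting and a permutation of coordinates, we may assume the following for every $K\in\mathcal L$:

- $\operatorname{aff}K$ is the graph in $\mathbb R^k\times\mathbb R^m$ of an affine map $t\mapsto z_t(K)$.
- The projection $D_K\subset\mathbb R^k$ of $\operatorname{ri}K$, an open convex set, contains a fixed point $t_*$.

Let $\mathcal L_t=\{K:t\in D_K\}$. The components are disjoint, so $z_t$ is injective on $\mathcal L_t$. Thus
$$\sigma_t(\mathcal A)=\operatorname{vol}z_t(\mathcal A\cap\mathcal L_t)$$
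defines a $\sigma$-finite Borel measure. Put $\sigma=\sigma_{t_*}$. By Fubini's theorem,
$$\operatorname{vol}(B\cap U)=\int_{\mathbb R^k}\int_{\mathcal L_t}\mathbf 1_B(t,z_t(K))\,\sigma_t(dK)\,dt.\tag{6}$$

**Step 1: good sets.** Fix $t_0,\dots,t_r$ and write $y_j(K)=(t_j,z_{t_j}(K))$. Call a compact set $\Lambda\subset\mathcal L$ *good* for these points if the coefficients of $t\mapsto z_t(K)$ and of all the $a_{n,K}$ are continuous on $\Lambda$, and $g_{n,K}(y_j(K))\to0$ uniformly on $\Lambda$ for each $j$.

Compact subsets of good sets are good. By the theorems of Lusin and Egorov, every $\sigma$-finite measure on $\{K:y_j(K)\in J(K)\text{ for all }j\}$ is inner regular with respect to good sets.

On a good set, the maps $z_{t_0},\dots,z_{t_r}$ are coherent. Indeed, for large $n$ and all $K,K'\in\Lambda$, (1) gives
$$a_{n,K'}(y_j(K))+n\operatorname{dist}(y_j(K),K')\le f_n(y_j(K))\le a_{n,K}(y_j(K))+\varepsilon.$$
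If $N$ bounds the slopes of the graphs on $\Lambda$, then
$$\operatorname{dist}(y_j(K),K')\ge(1+N^2)^{-1/2}|z_{t_j}(K)-z_{t_j}(K')|.$$
The maps $z_{t_j}$ are bounded on $\Lambda$. So for large $n$, inequality (2) holds with $A_{j,K}(w)=a_{n,K}(t_j,w)$, whose slope does not depend on $j$.

**Step 2: contraction.** Let $\mathcal A\subset\mathcal L$ be Borel, with $y_0(K),y_1(K)\in J(K)$ for all $K\in\mathcal A$. We claim that
$$\operatorname{vol}z_{(1-s)t_0+st_1}(\mathcal A)\ge(1-s)^m\operatorname{vol}z_{t_0}(\mathcal A),\qquad0<s<1.\tag{7}$$
Let $W\subset z_{t_0}(\mathcal A)$ be compact with positive volume. By measurable selection, lift the uniform law on $W$ to a probability $\mathsf P$ on $\mathcal A$. For a good set $\Lambda\subset\mathcal A$ of positive probability, apply Lemma 4 to $\mathsf P(\cdot\,|\Lambda)$ with $\alpha_0^m=\mathsf P(\Lambda)\operatorname{vol}W$ and $\alpha_1=0$. Letting $\mathsf P(\Lambda)\to1$ and taking the supremum over $W$ proves (7).

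**Step 3: absolute continuity.** Let $\mathcal A\subset\mathcal L_t\cap\mathcal L_{t'}$ satisfy $\sigma_{t'}(\mathcal A)=0$. For each $K\in\mathcal A$, the point $t'+(t'-t)/l$ lies in $D_K$ for some integer $l\ge1$. Split $\mathcal A$ according to $l$, and apply (7) with $t_0=t$ and this point as $t_1$. We obtain $\sigma_t(\mathcal A)=0$.

Hence $\sigma_t$ and $\sigma$ are equivalent on $\mathcal L_t$. Write $\sigma_t=R_t\,\sigma$ there, with $0<R_t<\infty$.

**Step 4: polynomial densities.** Let $S\subset\mathbb R^k$ be a closed nondegenerate simplex with rational vertices, and put $\mathcal L_S=\{K:S\subset D_K\}$. Choose rational interpolation nodes $\tau_l\in\operatorname{int}S$, with Lagrange basis $w_l$, for the polynomials of degree at most $m$.

Let $\Lambda\subset\mathcal L_S$ be good for the vertices of $S$. By Lemma 3, the function $t\mapsto\operatorname{vol}z_t(\Lambda)=\int_\Lambda R_t\,d\sigma$ is such a polynomial on $\operatorname{int}S$. Therefore
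$$\int_\Lambda\Big(R_t-\sum_lw_l(t)R_{\tau_l}\Big)\,d\sigma=0.$$
By inner regularity, for each $t\in\operatorname{int}S$,
$$R_t(K)=\sum_lw_l(t)R_{\tau_l}(K)\qquad\text{for }\sigma\text{-a.e. }K\in\mathcal L_S.\tag{8}$$

Outside one $\sigma$-null set, (8) holds for all $S$ and all rational $t\in\operatorname{int}S$. For such $K$, the polynomials attached to two simplices in $D_K$ agree whenever the interiors of the simplices overlap. Since $D_K$ is connected, they all equal one polynomial $\rho_K$, whose coefficients are Borel in $K$.

Using (8) again, for every real $t$ we have $R_t(K)=\rho_K(t)$ for $\sigma$-a.e. $K\in\mathcal L_t$. Insert this in (6) and exchange the integrals. This gives the formula in (i), after absorbing into $\rho_K$ the constant Jacobian of the graph map.

**Step 5: concavity.** Fix rational $t_0,t_1$ and $s\in(0,1)$, and put $t_s=(1-s)t_0+st_1$. Fix positive rationals $\alpha_0,\alpha_1,\beta$ with $\beta<(1-s)\alpha_0+s\alpha_1$. Suppose that
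$$\{K\in\mathcal L_{t_0}\cap\mathcal L_{t_1}:R_{t_0}\ge\alpha_0^m,\ R_{t_1}\ge\alpha_1^m,\ R_{t_s}\le\beta^m\}$$
has positive $\sigma$-measure. It then contains a good set $\Lambda$ with $0<\sigma(\Lambda)<\infty$. Apply Lemma 4 to $\sigma(\cdot\,|\Lambda)$ with the constants $\alpha_j\sigma(\Lambda)^{1/m}$. This gives $\sigma_{t_s}(\Lambda)>\beta^m\sigma(\Lambda)$, a contradiction.

So, for $\sigma$-a.e. $K$, the function $\rho_K^{1/m}$ is positive at the rational points of $D_K$ and satisfies the concavity inequality for rational data. By continuity it is concave on $D_K$, and it is then positive throughout $D_K$.

**Step 6: boundaries.** Let $\mathcal B_t=\{K:(t,z_t(K))\in J(K)\setminus\operatorname{ri}K\}$. If $K\in\mathcal B_t$, then $t$ belongs to the null set $\partial D_K$. By Fubini's theorem, $\sigma(\mathcal B_t)=0$ for a.e. $t$.

For such $t$, put $t'=(t+t_*)/2$. Then $\mathcal B_t\subset\mathcal L_{t'}$, so $\operatorname{vol}z_{t'}(\mathcal B_t)=0$ by Step 3. Now (7), with $t_0=t$ and $t_1=t_*$, gives $\operatorname{vol}z_t(\mathcal B_t)=0$. Since $z_t(\mathcal B_t)$ is the section of $Z$ at $t$, the set $Z$ is null. ∎

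## 5. Proof of Theorem B

**Step 1: dual functions on a component.** Lemma 1 provides functions
$$S_n(x,y)=c(x,y)-\ell_{n,x}(y)-\psi_n(y)\ge0,$$
with $\ell_{n,x}$ affine, $\pi(S_n)\le2^{-n}$ and $\hat\pi(S_n)\le\hat\pi(c)-\pi(c)+2^{-n}$.

Any sequence of nonnegative random variables has convex combinations of its tails that converge a.s. in $[0,\infty]$ [DS, Lemma A1.1]. Such combinations preserve the properties above. We may therefore assume that $S_n$ converges $\hat\pi$-a.s. The limit is finite by Fatou's lemma. Put
$$\Gamma=\{y\in C(x),\ S_n(x,y)\to0\}\ \subset\ \hat\Gamma=\{y\in C(x),\ \sup_nS_n(x,y)<\infty\}.$$
Choose a Borel set $E$ of full $\mu$-measure such that, for $x\in E$:

- $C(x)\in\mathcal L$ and $x\in I(x)$;
- $\pi_x$ has barycentre $x$, and $\pi_x(\Gamma_x)=1$;
- $I(x)\subset\operatorname{conv}\hat\Gamma_x$.

The last property holds a.e. because $\hat\pi(\hat\Gamma)=1$.

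Fix a component $I$ that meets $E$. For $x,x'\in E\cap I$,
$$\ell_{n,x'}(y)-\ell_{n,x}(y)\le c(x',y)-c(x,y)+S_n(x,y).\tag{9}$$
The left side is bounded above in $n$ at each point of $\hat\Gamma_x$, hence at each point of $I$. By symmetry it is bounded at each point of $I$, hence at each point of $\operatorname{aff}I$.

Fix $x_0\in E\cap I$ and a free ultrafilter on $\mathbb N$. On $\operatorname{aff}I$, let $\ell_x$ be the limit of $\ell_{n,x}-\ell_{n,x_0}$ along the ultrafilter, and put
$$\psi(y)=\inf_{x'\in E\cap I}\big[c(x',y)-\ell_{x'}(y)\big].$$
By (9), for every $x\in E\cap I$,
$$\ell_x+\psi\le c(x,\cdot)\text{ on }\operatorname{aff}I,\quad\text{with equality on }\Gamma_x,\quad\text{and }\psi\text{ is finite on }\hat\Gamma_x.\tag{10}$$
We will need no measurability of these functions.

**Step 2: averaged gradients are unique.** For $x\in E$, let $D(x)$ be the set of vectors $\sum\lambda_iP_x\nabla_xc(x,y_i)$, taken over all finite convex combinations $x=\sum\lambda_iy_i$ with $y_i\in\Gamma_x$ and $(x,y_i)\in O$. We claim that $D(x)$ has at most one element for $\mu$-a.e. $x$.

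The exceptional set is analytic. By Theorem A, it suffices to show that it is $\mathcal H^k$-null in each component $I$ of dimension $k\ge1$. Identify $\operatorname{aff}I$ isometrically with $\mathbb R^k$.

For an open ball $B$ with rational centre and radius, and an integer $j\ge1$, put
$$\Omega=\{y\in\mathbb R^k:|y|\le j,\ |\psi(y)|\le j\}.$$
If $O=\{x\ne y\}$, add the condition $\operatorname{dist}(y,B)\ge1/j$. Keep only those pairs $(B,j)$ for which $\bar B\subset\operatorname{int}\operatorname{conv}\Omega$. Define $D_\Omega(x)$ like $D(x)$, but using only points $y_i\in\Omega$.

Each $x\in E\cap I$ is interior to the convex hull of a finite subset of $\hat\Gamma_x\setminus\{x\}$. So, by (10), any two elements of $D(x)$ belong to $D_\Omega(x)$ for one of these countably many pairs with $x\in B$. We may therefore fix $(B,j)$.

For $x\in B$ and $z\in\operatorname{conv}\Omega$, define
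$$G(x,z)=\inf\Big\{\sum\lambda_i\big(c(x,y_i)-\psi(y_i)\big):y_i\in\Omega,\ \lambda_i\ge0,\ \sum\lambda_i=1,\ \sum\lambda_iy_i=z\Big\}.$$
The set $\bar B\times\bar\Omega$ is a compact subset of $O$, so $\nabla_xc$ is bounded and uniformly continuous on it. Thus $G$ is bounded, convex in $z$, and uniformly Lipschitz in $x$. On $B\times B$ it is continuous, with bounded subgradients in $z$.

Let $x,x'\in E\cap I\cap B$ and $\delta=x'-x$. Take $v\in D_\Omega(x)$ and $v'\in D_\Omega(x')$. By (10), the convex combinations defining $v$ and $v'$ attain $G(x,x)$ and $G(x',x')$. Using them as competitors gives
$$G(x',x)\le G(x,x)+v\cdot\delta+o(|\delta|),\qquad G(x,x')\le G(x',x')-v'\cdot\delta+o(|\delta|).$$
Add these inequalities. For any $\xi\in\partial_zG(x,x)$ and $\xi'\in\partial_zG(x',x')$, we get
$$\begin{aligned}(v'-v)\cdot\delta&\le[G(x',x')-G(x',x)]-[G(x,x')-G(x,x)]+o(|\delta|)\\&\le(\xi'-\xi)\cdot\delta+o(|\delta|).\end{aligned}$$
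As $x'\to x$, every cluster point of $\xi'$ lies in $\partial_zG(x,x)$, by continuity of $G$. Choosing $\xi$ nearest to $\xi'$ yields
$$(v'-v)\cdot\delta\le o(|\delta|)\qquad\text{as }x'\to x,\tag{11}$$
uniformly in $v,v'$.

Take distinct rational vectors $v_1,v_2$ and put $e=v_1-v_2$. Let $W$ be the set of $x\in E\cap I\cap B$ for which $D_\Omega(x)$ meets both balls of radius $|e|/8$ around $v_1$ and $v_2$. For $x,x'\in W$, (11) gives
$$e\cdot\delta\le\tfrac14|e||\delta|+o(|\delta|).$$
Near each of its points, $W$ therefore avoids an open cone with vertex at that point. By the Lebesgue density theorem for outer measure, $W$ is null. Countably many sets $W$ cover the exceptional set in $I$, and the claim follows.

**Step 3: affinity.** Fix $x\in E$ for which $D(x)$ has at most one element. Put
$$T=\{y\in\Gamma_x\cap\operatorname{supp}\pi_x:(x,y)\in O\}.$$
If $\pi_x(T)=0$, then $\pi_x=\delta_x$ and there is nothing to prove. Otherwise the normalized restriction of $\pi_x$ to $T$ has barycentre $x$ and support $\bar T$. Hence $x\in\operatorname{ri}\operatorname{conv}T$.

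Any finite subset of $T$ can therefore be enlarged to a finite set $\{y_i\}\subset T$ with $x=\sum\lambda_iy_i$ a convex combination and all $\lambda_i>0$. Suppose $\sum w_i=0$ and $\sum w_iy_i=0$. For small $\epsilon$, the weights $\lambda_i+\epsilon w_i$ also represent $x$. By the choice of $x$,
$$\sum w_iP_x\nabla_xc(x,y_i)=0.$$
So $P_x\nabla_xc(x,\cdot)$ respects all affine relations in $T$, and it extends from $T$ to an affine map. By continuity, the identity holds at every $y\in\operatorname{supp}\pi_x$ with $(x,y)\in O$. ∎

## 6. Proof of Theorem C

Apply Theorem B with $c=\pm|x-y|$ and $O=\{x\ne y\}$. Since $P_x(y-x)=y-x$ on $\operatorname{supp}\pi_x$, for $\mu$-a.e. $x$ there is an affine map $A(y)=b+M(y-x)$ with
$$\frac{y-x}{|y-x|}=A(y)\qquad\text{on }\operatorname{supp}\pi_x\setminus\{x\}.\tag{12}$$
The geometric use of (12) follows ideas of [GKL, D2].

Suppose $\pi_x\ne\delta_x$. Let $\pi_x^\circ$ be the normalized restriction of $\pi_x$ to $\mathbb R^d\setminus\{x\}$, and let $T$ be its support. Since $\pi_x^\circ$ has barycentre $x$, the vector $b=A(x)$ is the $\pi_x^\circ$-average of the unit vectors in (12). These vectors are not a.s. equal, again by the barycentre condition. So $|b|<1$. As $|A|=1$ on $T$, it follows that $x\notin T$.

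*Extremality.* Suppose $y\in T$ is a convex combination, with positive weights, of points $y_i\in T\setminus\{y\}$. Strict convexity of the unit ball gives $A(y_i)=A(y)$. By (12), $y$ and $y_1$ are distinct points of one ray from $x$. The affine map $A$ is then constant on the line through them, which contains $x$. This gives $|b|=1$, a contradiction. Hence $T=\operatorname{Ext}\operatorname{conv}T$.

*Distances.* Let $y=x+ru\in T$ with $r>0$ and $|u|=1$. Then $(\mathrm{Id}-rM)u=b$, so $r$ is a root of
$$\det(\mathrm{Id}-rM)^2-|\operatorname{adj}(\mathrm{Id}-rM)\,b|^2.$$
This polynomial has degree at most $2d$ and equals $1-|b|^2>0$ at $r=0$. So there are at most $2d$ distances, and $T$ is compact.

*The atom at $x$.* The measure $\pi_x(\{x\})\mu(dx)$ is dominated by $\mu\wedge\nu$. This finishes the proof for minimizers.

For maximizers we have $c=-|x-y|$. Let $x\ne x'$ be points of $E$ in the same component, with $x\in\Gamma_x$ and $x'\in\Gamma_{x'}$. By (10),
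$$(\ell_x-\ell_{x'})(x)\ge|x-x'|,\qquad(\ell_x-\ell_{x'})(x')\le-|x-x'|.$$
Hence $|\nabla\ell_x-\nabla\ell_{x'}|\ge2$, so each component contains only countably many such points. By Theorem A, $\pi_x(\{x\})=0$ for $\mu$-a.e. $x$ with $\dim I(x)\ge1$. When $\dim I(x)=0$ we have $\pi_x=\delta_x$, and the conclusion is trivial. ∎

## 7. Proof of Theorem D

We construct an optimal plan that sends each $x$ to a circle and one further point, with a continuum of points $x$ sharing each circle.

First let $d=5$, and write points as $(x_1,x_2,x_3)\in\mathbb R^2\times\mathbb R^2\times\mathbb R$. The parameters $(p,t,n)\in\mathbb R^2\times\mathbb R\times\mathbb R^2$ range over a small closed cube centred at $0$, which we shrink as needed. Put
$$n_3=\sqrt{1-|n|^2},\qquad s=\tfrac12-\tfrac54t,\qquad\varrho=\sqrt{1-s^2},$$
$$x(p,t,n)=(p,\ p+sn,\ t+sn_3),\qquad y(p,t,\omega)=(p+\varrho\omega,\ p,\ t),\quad\omega\in S^1.$$
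Then $|x(p,t,n)-y(p,t,\omega)|=1$. The map $x(\cdot)$ is a diffeomorphism near $0$, with $x(0)=x_*=(0,0,\frac12)$. So $p$ and $t$ are smooth functions of $x$ near $x_*$. Let $\mu$ be the image of the uniform law on the cube. Define
$$\Phi(x,y)=|y_2-p(x)|^2+\tfrac1{16}(y_3-t(x))^2-\tfrac12(|y-x|-1)^2.$$
The difference $\Phi-|y-x|$ is a function of $y$ plus a function affine in $y$. Its integral is therefore the same for all martingale couplings with given compactly supported marginals. It suffices to find distinct martingale couplings, with the same marginals, concentrated on
$$\Gamma=\Big\{(x,y):\Phi(x,y)=\min_{x'\in\operatorname{supp}\mu}\Phi(x',y)\Big\}.$$

**The circle.** Let $R=|y(\tilde p,\tilde t,\omega)-x(p,t,n)|$. When $p,t,n,\tilde p,\tilde t$ vanish, $\nabla_{\tilde p}R=\frac{\sqrt3}2\omega$ and $\partial_{\tilde t}R=\frac18$. On a small cube we therefore have
$$|R-1|\le|\tilde p-p|+\tfrac14|\tilde t-t|,\qquad\text{so}\qquad\tfrac12(R-1)^2\le|\tilde p-p|^2+\tfrac1{16}(\tilde t-t)^2.$$
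Thus $\Phi\ge0$ at these pairs, with equality when $(\tilde p,\tilde t)=(p,t)$. Hence $(x(p,t,n),y(p,t,\omega))\in\Gamma$.

**The further point.** Consider $y=x+(w,hn,hn_3)$ with $w\in\mathbb R^2$ and $h>0$, and now put $R=\sqrt{|w|^2+h^2}$. Differentiate $\Phi(\cdot,y)$ at $x$ in the coordinates $(p,t,n)$. The derivative in $n$ vanishes, because $(n,n_3)$ is a unit vector. The derivatives in $p$ and $t$ vanish exactly when
$$-2(s+h)n+(1-R^{-1})(w+hn)=0,$$
$$-\tfrac18(s+h)n_3+(1-R^{-1})\,h\,\big(n_3-\tfrac54\big)=0.$$
At $x_*$ these equations hold with $w=0$ and $h=\frac12$. Their Jacobian in $(w,h)$ at that point is $\operatorname{diag}(-1,-1,-\frac38)$. The implicit function theorem gives smooth solutions $w(x),h(x)$. Call the resulting point $T(x)$, so that $T(x_*)=y_*=(0,0,1)$.

For $x=x_*+\xi$ we have, up to errors $O(|\xi|^3)$,
$$t(x)=-4\xi_3-4|\xi_2-\xi_1|^2,\qquad|y_*-x|=\tfrac12-\xi_3+|\xi_1|^2+|\xi_2|^2.$$
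Consequently
$$\Phi(x_*+\xi,y_*)=-\tfrac1{16}+|\xi_1|^2+\tfrac12|\xi_2-\xi_1|^2+\tfrac12|\xi|^2+O(|\xi|^3).$$
So $\Phi(\cdot,y)$ is convex on a fixed ball around $x_*$ for all $y$ near $y_*$. Its critical points in that ball are minimizers, and therefore $(x,T(x))\in\Gamma$.

**The couplings.** Let $d\omega$ be the uniform law on $S^1$, and put $v=-sw/(h\varrho)$. For $|\theta|\le\frac14$ and $x=x(p,t,n)$, define
$$\pi_x^\theta=\frac s{s+h}\,\delta_{T(x)}+\int_{S^1}\delta_{y(p,t,\omega)}\Big[\frac h{s+h}(1+2v\cdot\omega)+\theta\operatorname{sgn}(n_1)(\omega_1^2-\omega_2^2)\Big]d\omega.$$
On a small cube the bracket is positive, since $h/(s+h)$ is near $\frac12$ and $v$ is near $0$. The term in $\theta$ has zero mass and zero first moment. So $\pi_x^\theta$ is a probability measure, and its mean displacement is
$$\frac s{s+h}(w,hn,hn_3)+\frac h{s+h}(\varrho v,-sn,-sn_3)=0.$$
The circle does not depend on $n$, and $\operatorname{sgn}(n_1)$ has mean zero given $(p,t)$. Hence the second marginal $\nu$ of $\pi^\theta=\mu(dx)\pi_x^\theta(dy)$ does not depend on $\theta$. The couplings $\pi^\theta$ are distinct and concentrated on $\Gamma$, so all of them are minimizers. The supports of $\mu$ and $\nu$ are compact and disjoint.

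For $d>5$, take the product of both marginals with the uniform law on $[0,1]^{d-5}$. Every martingale coupling leaves the extra coordinates fixed, since their second moments agree. The example therefore carries over. ∎

## 8. Proof of Theorem E

(i) Since $\nu(Z)=0$, Theorem A(ii) gives $Y\in I(X)$ q.s. Disintegrate any $\pi\in\mathcal M(\mu,\nu)$ along the common component $K$ of $X$ and $Y$. Because $K$ is both a function of $X$ and a function of $Y$, the conditional plans are martingale couplings with marginals $\mu_K$ and $\nu_K$. Conversely, any mixture of such couplings lies in $\mathcal M(\mu,\nu)$.

Every coupling of $\mu_K$ and $\nu_K$ lives on $K\times K$. The kernels of the conditional plan of $\hat\pi$ have closed convex support $K$. So $\operatorname{ri}K$ is the only component of this pair.

(ii) These sets are polar by (i). Conversely, by [DT, Theorem 2.5], every Borel polar set is contained in $\{X\in N_\mu\}\cup\{Y\in N_\nu\}\cup\{Y\notin\tilde J(X)\}$ for some null sets $N_\mu,N_\nu$ and some map $\tilde J\supset I$.

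(iii) We use [DT, Theorem 3.19 and Propositions 3.10 and 3.15]. They provide Borel functions $\varphi\in L^1_+(\mu)$, $\psi\in L^1_+(\nu)$, $h_0$ and $\theta\ge0$ with
$$\sup_\pi\pi(c)=\mu(\varphi)+\nu(\psi)+\sup_\pi\pi(\theta),$$
such that, for $x,x'$ outside a Borel $\mu$-null set $N$:

- $c(x,y)\le\varphi(x)+\psi(y)+h_0(x)\cdot(y-x)+\theta(x,y)$ for $y\in I(x)$;
- $\theta(x,\cdot)$ is finite and convex on $I(x)$, and $\theta(x,x)=0$;
- $\theta(x,\cdot)-\theta(x',\cdot)$ is affine on $I(x)$ whenever $I(x)=I(x')$.

Choose a Borel selection $x_K\in\operatorname{ri}K\setminus N$ with $C(x_K)=K$, for $K$ in a Borel subset of $\mathcal L$ of full $\eta$-measure. Put $f=\theta(x_K,\cdot)$ on each of these sets $\operatorname{ri}K$, and $f=0$ elsewhere. Then $f$ is Borel. For $\mu$-a.e. $x$,
$$\theta(x,y)=f(y)-f(x)-p(x)\cdot(y-x),\qquad y\in I(x),$$
where $p(x)$ is the tangential gradient of the affine function $f-\theta(x,\cdot)$. The map $p$ is Borel, being a limit of difference quotients.

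By (i), this identity and the inequality for $c$ hold q.s. Integrating first in $y$ gives $\pi(\theta)=\int(\pi_x(f)-f(x))\,\mu(dx)$ for every $\pi\in\mathcal M(\mu,\nu)$. Take $h=h_0-p$. ∎

## References

[ADM] S. Alesker, S. Dar, V. Milman, A remarkable measure preserving diffeomorphism between two convex bodies in $\mathbb R^n$, *Geom. Dedicata* 74 (1999).

[AKP] L. Ambrosio, B. Kirchheim, A. Pratelli, Existence of optimal transport maps for crystalline norms, *Duke Math. J.* 125 (2004).

[BHLP] M. Beiglböck, P. Henry-Labordère, F. Penkner, Model-independent bounds for option prices: a mass transport approach, *Finance Stoch.* 17 (2013).

[BHP] M. Beiglböck, M. Hasenbichler, G. Pammer, Bass martingales need not stretch, arXiv:2611.06758.

[BJ] M. Beiglböck, N. Juillet, On a problem of optimal transport under marginal martingale constraints, *Ann. Probab.* 44 (2016).

[BNT] M. Beiglböck, M. Nutz, N. Touzi, Complete duality for martingale optimal transport on the line, *Ann. Probab.* 45 (2017).

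[CD] L. Caravenna, S. Daneri, The disintegration of the Lebesgue measure on the faces of a convex function, *J. Funct. Anal.* 258 (2010).

[D1] H. De March, Quasi-sure duality for multi-dimensional martingale optimal transport, arXiv:1805.01757.

[D2] H. De March, Local structure of multi-dimensional martingale optimal transport, arXiv:1805.09469.

[DS] F. Delbaen, W. Schachermayer, A general version of the fundamental theorem of asset pricing, *Math. Ann.* 300 (1994).

[DT] H. De March, N. Touzi, Irreducible convex paving for decomposition of multi-dimensional martingale transport plans, *Ann. Probab.* 47 (2019); arXiv:1702.08298.

[GKL] N. Ghoussoub, Y.-H. Kim, T. Lim, Structure of optimal martingale transport plans in general dimensions, *Ann. Probab.* 47 (2019); numbering as in arXiv:1508.01806.

[K] A. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[L] D. G. Larman, A compact set of disjoint line segments in $E^3$ whose end set has positive measure, *Mathematika* 18 (1971).

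[M] R. McCann, A convexity principle for interacting gases, *Adv. Math.* 128 (1997).

[OS] J. Obłój, P. Siorpaes, Structure of martingale transports in finite dimensions, arXiv:1702.08433.

[ST] W. Schachermayer, B. Tschiderer, The decomposition of stretched Brownian motion into Bass martingales, arXiv:2406.10656.

[W] X. Wang, Convex order and moment persuasion, arXiv:2609.13696.
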